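\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{definition}{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\tG}{\tilde\Gamma}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}
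\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}

\title{Covers of Elliptic Curves in Degree $6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Kodaira dimension of the Hurwitz space of degree six covers of an elliptic curve by curves of large genus $g$. The space has dimension $2g-2$, and its Kodaira dimension is an explicit number between $g-2$ and $g+7$. For base curves of higher genus, the corresponding spaces are of general type. Hence Kanev's unirationality theorem for degrees at most five fails in degree six over every curve of positive genus.

The proof identifies a sextic cover of a curve $Y$ with an $E_8$-bundle on $Y \times \bP^1$ that has icosahedral symmetry. For elliptic $Y$, the spectral data of this bundle give the Iitaka fibration.
\end{abstract}

\tableofcontents

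\section{Introduction}

Hurwitz spaces parametrize the simply branched covers of a fixed curve with a given degree and number of branch points. Topologically, they are finite covers of configuration spaces. Algebraically, their birational type measures whether a general cover can be written down with free parameters.

In degree at most five, covers are described by linear algebra \cite{CE}. The Hurwitz spaces of $\bP^1$ in these degrees are unirational \cite{AC}. Kanev \cite{Kanev} proved the analogue over any curve of positive genus: if there are many branch points, then the covers whose direct image has a fixed determinant form a unirational variety. What happens in degree six is a natural problem, raised for example in the survey \cite{Verra} and, over $\bP^1$, in \cite{ST}. Gei\ss{} \cite{Geiss} proved unirationality over $\bP^1$ for finitely many genera. In the other direction, Farkas and Mullane \cite{FaM} obtained uniform results on the canonical class when the branch points are \emph{ordered}. In this paper the branch points are unordered, and we settle the problem for all base curves of positive genus when there are many branch points.

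Let $\cH_b(Y)$ be the space of degree six covers of a complex curve $Y$ with $b$ simple branch points and monodromy group $S_6$. If $Y$ is elliptic, then the covering curve has genus $g$, where $b = 2g-2$.

\begin{theorem}
\label{MainThm}
Let $E$ be an elliptic curve. For all sufficiently large $g$,
$$\kappa\left(\cH_{2g-2}(E)\right) = g + 7 - 2\epsilon_2 - 3\epsilon_3 - 4\epsilon_5,$$
where $\epsilon_p = 0$ if $p$ divides $g-1$, and $\epsilon_p = 1$ otherwise.
\end{theorem}

Thus these spaces are neither uniruled nor of general type. Few moduli spaces of curves are known to behave in this way; see the discussion in \cite{BM}. The same argument treats the remaining base curves of positive genus.

\begin{theorem}
\label{HigherGenusThm}
If $Y$ has genus at least two, then $\cH_b(Y)$ is of general type for all sufficiently large even $b$.
\end{theorem}

The main tool is a subgroup $\Gamma \cong A_5$ of $E_8$, found by Borovik \cite{Borovik}, whose centralizer is $S_6$. Let $\Gamma$ also act on $\bP^1$ as the icosahedral group. Then the trivial $E_8$-bundle on $\bP^1$ becomes a rigid equivariant bundle with automorphism group $S_6$, so a family of such bundles is the same thing as an \'etale cover of degree six. In Section \ref{BundleSect}, we show that the generic degeneration of this bundle corresponds to a simple branch point. This realizes $\cH_b(Y)$ as an open set of equivariant bundles on $Y \times \bP^1$.

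Restricting these bundles to the curves $Y \times \{t\}$ pulls back theta functions to $\cH_b(Y)$. As in the work of Li \cite{Li} on vector bundles over surfaces, they yield pluricanonical forms. The difficulty is to extend the forms to a smooth compactification. Over an elliptic curve there is no positivity to spare, so the estimate at each collision of two branch points has to be exact. This is carried out in Section \ref{BoundarySect}.

The upper bound in Theorem \ref{MainThm} comes from an equivariant form of the spectral construction of Friedman, Morgan and Witten \cite{FMW} and Donagi \cite{Donagi}, which is the subject of Section \ref{SpectralSect}. Both theorems are proven in Section \ref{KodairaSect}. We do not make the lower bound on $b$ explicit, and we make no claim about the Hurwitz spaces of $\bP^1$.

\section{Definitions and Previous Results}

\subsection{Geometry of Hurwitz Spaces}

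\noindent \textbf{Hurwitz Spaces}: Unless stated otherwise, $Y$ is a smooth connected projective complex curve of genus $h \geq 1$, and $\cH = \cH_b(Y)$. The space $\cH$ is finite and \'etale over the locus of reduced divisors in $\Sym^b Y$. It is irreducible for even $b \geq 12$ \cite{GHS}, and its members have no automorphisms. We identify a cover with its Galois closure $\tilde C \to Y$.

\medskip
\noindent \textbf{Kodaira Dimension}: The Kodaira dimension $\kappa(X)$ of a variety is that of any smooth projective model. If $X \dashrightarrow B$ is dominant and $F$ is a component of a general fiber, then \cite{Ueno}
\begin{equation}
\label{EasyAdd}
\kappa(X) \leq \kappa(F) + \dim B.
\end{equation}

\medskip
\noindent \textbf{Degenerate Covers}: The Fulton-MacPherson space $Y[b]$ \cite{FuM} has a boundary divisor $D_I$ for each $I \subset \{1, \ldots, b\}$ with $|I| \geq 2$. Its general point represents $Y$ with a line attached that carries the points of $I$. In a local coordinate $x$ on $Y$, a transversal to $D_I$ is given by placing these points at $x = \varepsilon z_i$, for distinct constants $z_i$. Let $\cK$ be the pullback of $K_{Y^b}$, and let $\psi_i$ be the cotangent class at the $i$'th point. Then
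\begin{equation}
\label{PsiEq}
\sum_i \psi_i = \cK + \sum_I |I| D_I.
\end{equation}

The space of covers in $\cH$ with ordered branch points is compactified by a smooth proper stack $Z$ of twisted covers \cite{ACV}. Its coarse space is finite over $Y[b]$, and it carries a family $\cC \to Z$ of admissible Galois covers. Let $D$ be a boundary component over $D_I$, and let $e$ be the order of the monodromy around the points of $I$. Then $D$ has a local equation $\tau$ with $\varepsilon = \tau^e$. The general fiber of $\cC$ over $D$ has $720/e$ nodes, at which $\cC$ has equation $uu' = \tau$.

\medskip
\noindent \textbf{Ages}: The \emph{age} of a linear map of finite order with eigenvalues $e^{2\pi i \vartheta_j}$, where $0 \leq \vartheta_j < 1$, is $\sum \vartheta_j$. Suppose that every nontrivial element of a finite linear group has age at least one. The \emph{Reid-Tai criterion} says that invariant pluricanonical forms then extend to every resolution of the quotient; see \cite{HM}.

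\subsection{Results on $E_8$}

\noindent \textbf{Roots}: Let $G$ be the complex group $E_8$, with Lie algebra $\fg$ and Weyl group $W$. It is simply connected and equal to $\mathrm{Aut}(\fg)$. We identify its cocharacters with the root lattice $\Lambda$, where roots satisfy $|\alpha|^2 = 2$. Then
$$\sum_{\alpha} \langle \alpha, \xi \rangle^2 = 60 |\xi|^2.$$
An involution $s$ has \emph{root type} if it is conjugate to $\alpha(-1)$ for a root $\alpha$. Its centralizer is then $(\SL_2 \times E_7)/\mu_2$, and $s$ is the element $-1$ of $\SL_2$. As a representation of this $\SL_2$,
\begin{equation}
\label{SL2Decomp}
\fg = \Sym^2 \bC^2 \oplus (\bC^2)^{56} \oplus \bC^{133}.
\end{equation}

\medskip
\noindent \textbf{The Icosahedral Group}: Let $\tG \subset \SL_2$ be the binary icosahedral group, so that $\Gamma = \tG/\pm 1 \cong A_5$ acts on $\bP^1$. The group $\tG$ is perfect. It has two faithful representations of dimension two, which are exchanged by the outer automorphism. Its invariant binary forms are generated in degrees $12$, $20$ and $30$, with one relation in degree $60$. Therefore the space $J_{2n}$ of invariants of degree $2n$ satisfies
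\begin{equation}
\label{KleinEq}
\dim J_{2n} = 1 + \frac{n}{30} - \left\{\frac{n}{2}\right\} - \left\{\frac{n}{3}\right\} - \left\{\frac{n}{5}\right\},
\end{equation}
where braces denote fractional parts.

The following is due to \cite{Borovik}; see also \cite{LiS, FG}.

\begin{theorem}[Borovik]
\label{BorovikThm}
There is an embedding $\Gamma \subset G$ whose centralizer $S$ is isomorphic to $S_6$ and whose normalizer induces every automorphism of $\Gamma$. The elements of $\Gamma$ of orders $2$, $3$ and $5$ have semisimple centralizers in $G$, of types $D_8$, $A_8$ and $A_4 \times A_4$.
\end{theorem}

We fix this embedding throughout. Note that $\fg^{\Gamma} = 0$.

\medskip
\noindent \textbf{Bundles on Curves}: The stack $\Bun_G(Y)$ is smooth and irreducible. Its Picard group has a generator $\Theta$ such that, for every line bundle $L$ on $Y$,
$$\det R\Gamma(Y, \ad P \otimes L)^{-1} \cong \Theta^{60}$$
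\cite{LaS, Sorger}. If $\deg L = h-1$, then this bundle has a canonical section $\theta_L$, which vanishes exactly where $\ad P \otimes L$ has cohomology.

A $G$-bundle $P$ on an elliptic curve is \emph{regular} if it is semistable and $h^0(\ad P) = 8$. We collect what we need from \cite{Looijenga, Laszlo, FMW, FrM}.

\begin{theorem}
\label{EllipticThm}
Let $E$ be an elliptic curve.
\begin{enumerate}[label=(\roman*)]
\item The ring $\bigoplus_n H^0(\Bun_G(E), \Theta^n)$ is a polynomial ring on generators $f_0, \ldots, f_8$ of degrees
$$(a_0, \ldots, a_8) = (1,2,2,3,3,4,4,5,6).$$
Their common zeros are the unstable bundles. They identify the moduli space $M = (E \otimes \Lambda)/W$ of semistable bundles with $\bP(a_0, \ldots, a_8)$.
\item The bundles that are not regular have codimension at least two. A general bundle $P$ is induced from a general point of $E \otimes \Lambda$, and $H^1(\ad P)$ maps isomorphically to the tangent space of $M$.
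\item For any connected semisimple group, a general bundle on $E$ of any given topological type is flat and unitary.
\end{enumerate}
\end{theorem}

\section{From Covers to $E_8$-Bundles}
\label{BundleSect}

In this section, we embed $\cH$ as an open substack of the stack of $\Gamma$-equivariant $G$-bundles on $Y \times \bP^1$. For such a bundle $P$, we write $P^y$ for its restriction to $\{y\} \times \bP^1$ and $P_t$ for its restriction to $Y \times \{t\}$. The bundles $\cO(n)$ are pulled back from the second factor.

\subsection{Elements of the Centralizer}

\begin{lemma}
\label{NormLem}
Let $\xi \in \Lambda \otimes \bQ$, and assume that $\exp(2\pi i \xi)$ is conjugate to $s \in S$.
\begin{enumerate}[label=(\roman*)]
\item If $s$ has order three, then $|\xi|^2 \geq 2/3$.
\item If $s$ is an even involution, then it is not of root type, and $|\xi|^2 \geq 1$.
\end{enumerate}
\end{lemma}

\begin{proof}
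(i) We have $3\xi \in \Lambda$. If $|3\xi|^2 \leq 4$, then $|\langle \alpha, 3\xi \rangle| < 3$ for every root. The centralizer of $\exp(2\pi i \xi)$ is then the Levi subgroup of $\xi$, which has infinite center. This is impossible because the center of $C_G(s)$ commutes with $\Gamma$. Hence $|3\xi|^2 \geq 6$.

(ii) The element $s$ lies in a Klein four-group of $S$ whose three involutions are conjugate. Assume that they have root type. Two commuting semisimple elements of $G$ lie in a maximal torus, so these involutions are $\alpha(-1)$, $\beta(-1)$ and $(\alpha+\beta)(-1)$, for roots $\alpha$ and $\beta$. Since $\alpha + \beta$ is congruent to a root modulo $2\Lambda$, the number $\langle \alpha, \beta \rangle$ is odd. A root that pairs evenly with both $\alpha$ and $\beta$ is therefore orthogonal to both. Thus the connected centralizer of the four-group has a central torus of rank two.

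The full centralizer has abelian component group, because it is the centralizer of a semisimple element in the connected group $C_G(s)$. The perfect group $\Gamma$ therefore lies in the identity component and commutes with that torus, which is a contradiction. It follows that $2\xi$ is not a root, so $|2\xi|^2 \geq 4$.
\end{proof}

Let $s \in S$ have root type. The projection of $\Gamma \subset C_G(s)$ to $\mathrm{PSL}_2$ is nontrivial because $S$ is finite. It lifts to one of the two faithful representations of $\tG$ of dimension two.

\begin{definition}
An involution $s \in S$ is \emph{adapted} if it has root type and this representation is the standard one. An \emph{adapted cover} of a smooth curve is a smooth Galois $S$-cover, not necessarily connected, all of whose local monodromies are adapted.
\end{definition}

For adapted $s$, there is a unique parametrization $j_s: \SL_2 \to G$ of the factor $\SL_2$ such that the embedding of $\Gamma$ is $\gamma \mapsto j_s(\gamma)\rho_s(\gamma)$ for a homomorphism $\rho_s: \tG \to E_7$.

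\subsection{The Construction}

Let $Q_0 = \bP^1 \times G$ with the diagonal action of $\Gamma$. This equivariant bundle is rigid and has automorphism group $S$.

\medskip
\noindent \textbf{The Local Model}: On $\bC \times \bP^1$, with coordinate $x$ on the first factor, let
$$0 \to \cO(-1) \to \cE \to \cO(1) \to 0$$
be $x$ times the Euler extension. It is $\SL_2$-equivariant. For adapted $s$, let $P(s)$ be the $G$-bundle induced from $\cE$ by $j_s$. The action of $\tG$ on $\cE$, multiplied by $\rho_s$, gives an action of $\Gamma$ on $P(s)$.

After the substitution $x = w^2$, the bundle $\cE$ becomes the following modification of the trivial bundle:
\begin{equation}
\label{HeckeEq}
w^{-1}\cO(-1) + w\,(\bC^2 \otimes \cO).
\end{equation}
The involution $w \mapsto -w$ changes the sign of its generators. Hence, over $x \neq 0$, the bundle $P(s)$ is the twist of $Q_0$ with monodromy $s$.

\medskip
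\noindent \textbf{The Bundle of a Cover}: Let $\tilde C \to Y$ be an adapted cover. Pull $Q_0$ back to $\tilde C \times \bP^1$. At each ramification point, with stabilizer $\langle s \rangle$, apply the modification (\ref{HeckeEq}) through $j_s$. The result is $S \times \Gamma$-equivariant, and it descends to a $\Gamma$-equivariant bundle $P(\tilde C)$ on $Y \times \bP^1$. The construction works in families. It also works over nodal curves, provided that the cover is \'etale over the nodes. The cover is recovered from $P = P(\tilde C)$ as the torsor of isomorphisms $Q_0 \cong P^y$.

The cohomology of $\ad P \otimes \cO(-1)$ along $\bP^1$ is a torsion sheaf on $Y$ in degree one. At a branch point, $\cE$ contributes length one and $\Sym^2 \cE$ contributes length four. By (\ref{SL2Decomp}), the total length there is $60$, and Riemann-Roch gives
\begin{equation}
\label{Ch2Eq}
\int_{Y \times \bP^1} \ch_2(\ad P) = -60b.
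\end{equation}

\subsection{Deformations}

Let $\cB$ be the connected component containing $Q_0$ in the stack of equivariant $G$-bundles on $\bP^1$. It is smooth of dimension zero, and $Q_0$ is its open point.

By Grothendieck's theorem, any $Q \in \cB$ is induced from $\cO(1)$ by some $\lambda \in \Lambda$. Thus $\ad Q = \bigoplus_n \fg_n \otimes \cO(n)$, where the $\fg_n$ are the weight spaces of $\lambda$. The automorphism group of the underlying bundle has Levi subgroup $C_G(\lambda)$. Finite subgroups can be conjugated into Levi subgroups, so the action of $\tG$ is the one coming from $\cO(1)$, multiplied by a homomorphism $\rho: \tG \to C_G(\lambda)$. There are finitely many classes of $\rho$ for each $\lambda$. Hence the isomorphism classes stratify $\cB$, and the class of $Q$ has codimension
$$\dim H^1(\ad Q)^{\Gamma} = \dim H^0(\ad Q)^{\Gamma}.$$

\begin{lemma}
\label{CodimOneLem}
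If $Q \in \cB$ has codimension one, then its versal deformation is $P(s)$ for an adapted involution $s$.
\end{lemma}

\begin{proof}
We have $\lambda \neq 0$, and $\lambda$ acts on $Q$ by equivariant automorphisms. We compute its trace on $H^0(\ad Q)^{\Gamma} - H^1(\ad Q)^{\Gamma}$ in two ways. The first space is spanned by $\lambda$, and the second is a line in some $\fg_n \otimes H^1(\cO(n))$. Therefore the trace equals $\langle \alpha, \lambda \rangle$ for some root $\alpha$.

The trace is also the average over $\gamma \in \Gamma$ of the trace of $\gamma \circ \ad \lambda$ on $H^0(\ad Q) - H^1(\ad Q)$. The identity contributes
$$\sum_n n(n+1) \dim \fg_n = 60|\lambda|^2.$$
For $\gamma \neq 1$, the holomorphic Lefschetz formula expresses the contribution through the traces of $\gamma \circ \ad \lambda$ on the fibers over the fixed points. The conjugacy class by which $\gamma$ acts on such a fiber is constant on $\cB$. By Theorem \ref{BorovikThm}, its fixed Lie algebra is semisimple. This algebra contains $\lambda$, so $\lambda$ has trace zero on every eigenspace of $\gamma$, and the contribution vanishes.

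Hence $|\lambda|^2 = \langle \alpha, \lambda \rangle \leq \sqrt{2}\,|\lambda|$, so $\lambda$ is a root. Let $j: \SL_2 \to G$ be its root subgroup. Since $\tG$ is perfect, $\rho$ takes values in the derived group $E_7$ of $C_G(\lambda)$, which commutes with $j(\SL_2)$. The family built from $\cE$, $j$ and $\rho$ has central fiber $Q$ and nonzero Kodaira-Spencer class, so it is versal. Its general fiber is the trivial bundle with the action $j\rho$. This is an open point of $\cB$, so it is $Q_0$. After a conjugation, $j\rho$ is our embedding of $\Gamma$, and $s = j(-1)$ is adapted.
\end{proof}

\begin{proposition}
\label{DensityProp}
Let $Y$ have any genus, and let $P$ be an equivariant bundle on $Y \times \bP^1$ with $P^y \cong Q_0$ for some $y$. Then the equivariant deformations of $P$ are unobstructed, and a general one comes from an adapted cover.
\end{proposition}

\begin{proof}
Let $p$ be the projection to $Y$. The sheaf $(p_* \ad P)^{\Gamma}$ is zero, and $N = (R^1p_* \ad P)^{\Gamma}$ is torsion. Thus
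$$H^2(\ad P)^{\Gamma} = 0 \quad \text{and} \quad H^1(\ad P)^{\Gamma} = H^0(N).$$
The last space surjects onto $H^1(\ad P^y)^{\Gamma}$ for every $y$. If $T$ is the base of a versal deformation, it follows that $T \times Y \to \cB$ is smooth. A general deformation therefore misses the strata of codimension at least two and is transverse to those of codimension one. Away from finitely many points of $Y$, it is the twist of $Q_0$ by an $S$-torsor. Near each of these points, it is a model $P(s)$ by Lemma \ref{CodimOneLem}.
\end{proof}

\subsection{A Vanishing Theorem}

The proof of the next lemma inserts instantons into a trivial bundle, as in the factorization property of \cite{BFG}.

\begin{lemma}
\label{TailLem}
There is an adapted cover of $\bP^1$ whose bundle $P$ satisfies $H^0(\ad P \otimes \cO(58)) = 0$.
\end{lemma}

\begin{proof}
Here $Y = \bP^1$. Choose points $t_1, \ldots, t_r$ in distinct free orbits of $\Gamma$. Over a neighborhood $U_j$ of $t_j$, consider the extension of $\cO_Y(1)$ by $\cO_Y(-1)$ with class $t - t_j$. Induce a $G$-bundle on $Y \times U_j$ through a root subgroup, and trivialize it along $\{\infty\} \times U_j$. This trivialization extends uniquely to $Y \times (U_j \setminus t_j)$. Use it to glue the bundle into the pullback of $Q_0$, and transport the result to the rest of the orbit by $\Gamma$. We obtain an equivariant bundle $P$ with $P^{\infty} = Q_0$.

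A section of $\ad P \otimes \cO(58)$ is constant along $Y$ for general $t$. It is therefore determined by its value $\phi \in \fg \otimes H^0(\cO(58))$ at $y = \infty$. The global sections of $\ad P_{t_j}$ take values in a proper parabolic subalgebra, so $\phi(t_j)$ lies in that subalgebra. By changing the trivialization, we can replace it by any conjugate. The conjugates have zero intersection, so finitely many suitable choices force $\phi = 0$. The lemma follows from Proposition \ref{DensityProp} and semicontinuity.
\end{proof}

\begin{corollary}
\label{OpenCor}
There is an isomorphism $S \cong S_6$ under which the adapted involutions are the transpositions. With this identification, $\tilde C \mapsto P(\tilde C)$ is an open immersion of $\cH$ into the stack of equivariant bundles.
\end{corollary}

\begin{proof}
The cover in Lemma \ref{TailLem} cannot be trivial, so an adapted involution $s$ exists. Its conjugates in $S$ are adapted. Conjugate $s$ by an element of $G$ that induces an outer automorphism of $\Gamma$. This gives an involution of root type in $S$ that is not adapted. Both involutions are odd by Lemma \ref{NormLem}. Hence exactly one of the two classes of odd involutions is adapted. These classes are exchanged by an automorphism of $S_6$, which proves the first claim.

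For $P = P(\tilde C)$, the sheaf $N$ above has length one at each branch point, and moving that branch point gives a generator. Thus the map is \'etale. It is injective and preserves automorphism groups because the bundle determines the cover.
\end{proof}

\begin{proposition}
\label{VanishingProp}
For all sufficiently large even $b$, the bundle $P$ of a general member of $\cH$ has the following property. For every $t \in \bP^1$, with stabilizer $\Gamma_t$, the restriction
$$H^1(\ad P)^{\Gamma} \to H^1(Y, \ad P_t)^{\Gamma_t}$$
is surjective.
\end{proposition}

\begin{proof}
An orbit of $\Gamma$ has at most $60$ points. By Serre duality, it suffices to prove that
$$H^0(\ad P \otimes K_Y \otimes \cO(58)) = 0.$$
Let $b_1$ be the number of branch points of the cover in Lemma \ref{TailLem}. It is positive and even. Fix a member of $\cH_{b_0}(Y)$, and attach copies of that cover of $\bP^1$ at $n$ general points of $Y$, gluing along unramified fibers. Pull $K_Y$ back to the resulting nodal base curve. A section vanishes over the attached lines by the lemma, so it vanishes over the $n$ points of $Y$. For all large $n$, it is zero.

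The nodal curve is the special fiber of a blow-up of the product of $Y$ with a disc. Move the branch points in this family. The cover deforms with them because it is \'etale over the nodes, and the nearby covers lie in $\cH_{b_0 + nb_1}(Y)$. They satisfy the vanishing by semicontinuity. We conclude by letting $b_0$ run over representatives of the even residue classes modulo $b_1$, and using the irreducibility of $\cH$.
\end{proof}

From now on, $b$ is large enough for this proposition to hold.

\section{The Boundary of the Hurwitz Space}
\label{BoundarySect}

In this section, we turn theta functions into pluricanonical forms. The pullback $\cT$ of $\Theta$ under $\tilde C \mapsto P(\tilde C)_t$ is a line bundle on $\cH$ that does not depend on $t \in \bP^1$. Let $\theta_{t,L} \in H^0(\cH, \cT^{60})$ be the pullback of $\theta_L$. It is nonzero if $\Gamma_t$ is trivial and $H^0(L) = 0$. Indeed, the map to $\Bun_G(Y)$ is then dominant by Proposition \ref{VanishingProp}, and $\theta_L$ does not vanish at the trivial bundle.

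Let $D$ be a boundary component of $Z$ over $D_I$. If $|I| \geq 3$, then set $c_D = 0$. If $|I| = 2$, then set
$$c_D = 2, \quad 1, \quad 2/3$$
according as the two transpositions are equal, disjoint, or do not commute.

\subsection{Poles of Theta Functions}

The exponents below are analogous to those of isomonodromic tau functions \cite{Jimbo}.

\begin{proposition}
\label{PoleProp}
Given $(t, L)$, there are an integer $n > 0$ and an isomorphism $\cT^{60n} \cong K_{\cH}^{15n}$ with the following property. As a rational section of $\cK^{15n}$ on $Z$, the section $\theta_{t,L}^n$ has order at least
$$30n\left(c_D - \frac{|I|}{2}\right) \ord_D(\varepsilon)$$
along every boundary component $D$.
\end{proposition}

\begin{proof}
We freely remove subsets of codimension two from $Z$, and we write $\pi_*$ for pushforward to $Z$. Let $V$ be the vector bundle on $\cC$ obtained from $\fg \otimes \cO$ by the modifications (\ref{HeckeEq}) at the given value of $t$. Near the reduced ramification divisor $R_i$ over the $i$'th branch point, it has the form $\bigoplus_k \fg_k \otimes \cO(kR_i)$, where $\sum k^2 \dim \fg_k = 120$. Since $4\pi_*R_i^2 = -720\psi_i$, we have
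\begin{equation}
\label{VEq}
\pi_*\ch_2(V) = 60 \sum_i \pi_* R_i^2 = -720 \cdot 15 \sum_i \psi_i.
\end{equation}

Let $q: \cC \to Y \times Z$ be the natural map. Away from the locus where branch points collide, which has codimension two, $V$ descends to $Y \times Z$. Let $V'$ be its reflexive extension, which we may assume to be locally free. Then $\theta_{t,L}$ extends to a regular section of $\det R\pi_*(V' \otimes L)^{-1}$. By Grothendieck-Riemann-Roch, this bundle has class $-\pi_*\ch_2(V')$ in $\mathrm{Pic}(Z) \otimes \bQ$.

Over $D$, the bundles $V$ and $q^*V'$ differ only along the divisor $B \subset \cC$ lying over the attached line. We compare them on a transversal where the colliding points are $x = \tau^e z_i$. Near $B$, the family then agrees with the total space of a line bundle over $B$. The group $\bC^*$ scales its fibers and commutes with $S$. It acts on $(x, \tau)$ with weights $(e, 1)$. Let it act trivially on $\fg$. Then $V$ is pulled back from $B$, and $V'$ is an equivariant bundle on the $(x,\tau)$-plane.

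Choose a homogeneous basis $v_j$ of $V'$, with degrees $n_j$. The $v_j$ form a basis of $V$ along every nonzero orbit of $\bC^*$. By homogeneity, $V = \bigoplus_j \cO(n_j B)v_j$ near $B$.

The bracket and the nondegenerate Killing form extend to the fiber of $V'$ at the origin, so this fiber is isomorphic to $\fg$. The group $\bC^*$ acts on it by a cocharacter of $G$, which we write as $e\xi_D$. Thus $\sum n_j^2 = 60e^2|\xi_D|^2$. Since $\pi_*B^2 = -(720/e)D$, the contribution of $D$ to $\pi_*(\ch_2(V) - \ch_2(q^*V'))$ is
$$\frac{1}{2}\sum_j n_j^2 \, \pi_*B^2 = -720 \cdot 30|\xi_D|^2 \, eD.$$
Combining this with (\ref{PsiEq}) and (\ref{VEq}) yields
\begin{equation}
\label{ClassEq}
-\pi_*\ch_2(V') = 15\cK - 30\sum_D \left(|\xi_D|^2 - \frac{|I|}{2}\right)\ord_D(\varepsilon)\, D.
\end{equation}

We claim that $|\xi_D|^2 \geq c_D$. Only the case $|I| = 2$ needs proof. The subgroup $\mu_e \subset \bC^*$ fixes the line $\tau = 0$. It acts on the fibers of $V'$ over $x \neq 0$ through the monodromy around $I$, and its conjugacy class is constant along the line. Hence $\exp(2\pi i \xi_D)$ is conjugate to a generator of the cyclic group generated by this monodromy. For $e = 2$ and $e = 3$, the claim is now Lemma \ref{NormLem}. For $e = 1$, each component of $B$ is a line with two ramification points that have the same stabilizer. There $V$ restricts to $\bigoplus_k \fg_k \otimes \cO_{\bP^1}(2k)$, which is not trivial. Therefore $\xi_D$ is a nonzero element of $\Lambda$, and $|\xi_D|^2 \geq 2$.

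A multiple of (\ref{ClassEq}) gives the required isomorphism on the space with ordered branch points. The tensor product of its translates under $S_b$ descends to $\cH$ and satisfies the same estimates.
\end{proof}

\subsection{Extension of Pluricanonical Forms}

\begin{theorem}
\label{ExtensionThm}
Let $\Omega$ be a regular $m$-canonical form on $\cH$. Assume that, as a section of $\cK^m$, it has order at least $m(c_D - |I|/2)\ord_D(\varepsilon)$ along every boundary component $D$ of $Z$. Then $\Omega$ is regular on every smooth projective model of $\cH$.
\end{theorem}

Let $v$ be the valuation of a prime divisor on such a model. The branch divisor has a limit in $\Sym^b Y$ along $v$. The theorem follows from the next two lemmas, which distinguish cases according to its multiplicities. The count in the first is in the spirit of \cite{GKM}.

\begin{lemma}
\label{BigClusterLem}
If the limit has a point of multiplicity $k \geq 4$, then $\Omega$ is regular along $v$.
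\end{lemma}

\begin{proof}
Extend $v$, with rational values, to the field over which the branch points are ordered. Let $x_i$ be their values in a rational function on $Y$ that gives a coordinate at all limit points. They are Puiseux series in a uniformizer $u$ of $v$, and they are permuted by the substitution $\iota: u^r \mapsto e^{2\pi i r}u^r$.

Put $A = 1 + \ord_v(\Omega)/m$. This is the order of $\Omega^{1/m}$ relative to a logarithmic volume form, so it can be computed in the larger field. We must show that $A \geq 1$.

A \emph{cluster} is a set $I$ of at least two branch points with a common limit that is cut out by an inequality $v(x_j - x_i) \geq r$, for some $i$ and some $r > 0$. Its \emph{depth} $d_I$ is the least valuation of a difference of two of its members. Its \emph{children} are its maximal proper subclusters and its remaining points. Let $\ell_I$ be $d_I$ minus the depth of the parent of $I$, with $\ell_I = d_I$ if $I$ is maximal. Then $v(D_I) = \ell_I$, and $v(D_I) = 0$ for subsets that are not clusters. Since $Z$ is normal and $c_D \geq 0$, the coefficient of $dx_1 \wedge \cdots \wedge dx_b$ in $\Omega^{1/m}$ has valuation at least $-\sum_I \ell_I|I|/2$.

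For each cluster, average the $x_i$ over each child, and let $U_I$ be the complex span of the differences of these averages. Every $y \in U_I$ satisfies $v(y) \geq d_I$. Call $v(y) - d_I$ the \emph{excess} of $y$. Choose a basis of each $U_I$, and let $X$ be the total excess of these bases. Together with one $x_i$ for each limit point, they form a linear system of coordinates. The logarithmic order of $\bigwedge dy$ is at least $\sum v(y)$, and
$$\sum_I d_I \dim U_I = \sum_I \ell_I(|I|-1).$$
If $d$ is the depth of the maximal cluster $I_0$ with $k$ elements, it follows that
\begin{equation}
\label{AEq}
A \geq \sum_I \ell_I\left(\frac{|I|}{2} - 1\right) + X \geq \frac{d(k-2)}{2} + X.
\end{equation}

Let $e$ be the denominator of $d$, so $d \geq 1/e$. If $e = 1$, then we are done. Otherwise, subtract the average over $I_0$ from the averages over its children. The resulting coefficients of $u^d$ are distinct, and $\iota$ multiplies them by a primitive $e$'th root of unity. Hence the children form $j \geq 1$ orbits of size $e$, together with at most one fixed child.

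Choose a basis of $U_{I_0}$ consisting of eigenvectors of $\iota$. An eigenvector with eigenvalue $e^{2\pi i \vartheta}$ has valuation congruent to $\vartheta$ modulo $\bZ$. The $e$ characters therefore force excesses of at least $0, 1/e, \ldots, (e-1)/e$, in some order. The space $U_{I_0}$ is the permutation representation on the children with one trivial summand removed. Consequently,
$$X \geq \frac{j(e-1)}{2} \quad \text{if there is a fixed child,} \qquad X \geq \frac{j(e-1)}{2} - \frac{e-1}{e} \quad \text{otherwise.}$$

Assume that $e \geq 3$. If there is a fixed child, then $X \geq 1$. If not, then $e$ divides $k$, and (\ref{AEq}) gives
$$A \geq \frac{(k-2) + (e-1)(e-2)}{2e}.$$
This is at least one, because either $e = 3$ and $k \geq 6$, or $k \geq e \geq 4$.

Assume that $e = 2$, so $A \geq (k-2)/4 + X$. We are done if $k \geq 6$. We are also done if there is a fixed child or $j \geq 2$, because then $X \geq 1/2$. In the remaining case, $I_0$ consists of two pairs of equal depth that are exchanged by $\iota$. On the span of their two differences, the eigenvalues of $\iota$ have ratio $-1$. Replace the two differences by eigenvectors. Their valuations are at least the common depth and differ by an element of $\frac{1}{2} + \bZ$. Again $X \geq 1/2$, so $A \geq 1$.
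\end{proof}

\begin{lemma}
\label{SmallClusterLem}
If all multiplicities in the limit are at most three, then $\Omega$ is regular along $v$.
\end{lemma}

\begin{proof}
Consider the stack of finite flat, generically \'etale covers $C \to Y$ of degree six whose discriminant has multiplicities at most three. Let $\cN$ be the closure of $\cH$ in it. This is a separated Deligne-Mumford stack, since a flat cover of a regular surface is determined by its restriction to the complement of a finite set. The valuation $v$ has a center on its coarse space. Indeed, after a finite extension $R$ of the valuation ring, the normalization of $Y \times \mathrm{Spec}\, R$ in the generic cover is flat and has a generically \'etale special fiber.

A point of $C$ with delta invariant $\delta$, local degree $n$ and $r$ branches contributes $2\delta + n - r$ to the discriminant. Thus the possible local equations $F(x,w) = 0$ are
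$$w^n = x \quad (n \leq 4), \qquad w^2 = x^2, \qquad w^2 = x^3, \qquad w(w^2 - x) = 0.$$
It follows that $\cN$ is quasi-finite over $\Sym^b Y$. It is also smooth, because the deformation space of the cover is the product of the local spaces $\cO_C/(\partial F/\partial w)$.

Along a divisor of $\cN \setminus \cH$, exactly two branch points collide. The curve acquires a node, two ramification points in one fiber, or a triple ramification point. A transverse coordinate is $\varepsilon^2$, $\varepsilon$, or $\varepsilon^{2/3}$, respectively, which is $\varepsilon^{c_D}$ in each case. By assumption, $\Omega^{1/m}$ vanishes at least as much as $\varepsilon^{c_D - 1}d\varepsilon$. Hence $\Omega$ is regular on $\cN$. By the Reid-Tai criterion, it remains to show that every automorphism $\phi \neq 1$ of a cover in $\cN$ has age at least one.

A point that contributes at least two to the discriminant is the only such point in its fiber, so $\phi$ fixes it. At a fixed point of local degree two, $\phi$ acts trivially on the local deformations. The nontrivial actions in a fiber are therefore the following.
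\begin{center}
\begin{tabular}{l|c}
Action of $\phi$ & Contribution to the age \\
\hline
exchanges two simple ramification points & $1/2$ \\
cycles three simple ramification points & $1$ \\
order three at $w^3 = x$ & $\geq 1/3$ \\
order two at $w^4 = x$ & $1/2$ \\
order four at $w^4 = x$ & $\geq 3/4$ \\
order two at $w(w^2-x) = 0$ & $1$
\end{tabular}
\end{center}

Assume that the age is less than one. Then $\phi$ acts trivially on the deformations of every singular point, and on those of all but at most two fibers. After a general $\phi$-invariant deformation, which preserves the age, $C$ is smooth and connected and has an ordinary branch point. The ramification point over it is fixed, so $\phi$ has order two.

Now only the first and fourth rows can occur, and they correspond exactly to the branch points of the triple cover $C/\phi \to Y$, all of which are simple. Their number is even and each contributes $1/2$, so there are none. Thus $\phi$ acts trivially on the whole deformation space. This is a contradiction because the members of $\cH$ have no automorphisms.
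\end{proof}

\begin{corollary}
\label{FormsCor}
Let $n$ be as in Proposition \ref{PoleProp}. For every $l \geq 1$ and every symmetric section $\eta$ of $K_{Y^b}^{15nl}$, the product $\theta_{t,L}^{nl}\,\eta$ is a regular $30nl$-canonical form on every smooth projective model of $\cH$.
\end{corollary}

\begin{proof}
It satisfies the hypothesis of Theorem \ref{ExtensionThm} with $m = 30nl$.
\end{proof}

\section{The Spectral Map}
\label{SpectralSect}

In this section, $Y = E$ is elliptic and $b = 2g-2$. A bundle $P$ in $\cH$ defines a $\Gamma$-invariant map $\bP^1 \to \Bun_G(E)$. By (\ref{Ch2Eq}), the pullback of $\Theta$ is $\cO(b)$. Its linearization is the standard one because $\tG$ is perfect. Thus $f_i$ pulls back to an invariant binary form of degree $a_ib$. These forms define the \emph{spectral map}
$$\sigma: \cH \dashrightarrow \mathbf{P} = \left(\bigoplus_{i=0}^8 J_{a_ib} \setminus \{0\}\right) \Big/ \, \bC^*,$$
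where $\bC^*$ acts on the $i$'th summand with weight $a_i$.

\subsection{The Image}

\begin{lemma}
\label{DimLem}
We have $\dim \mathbf{P} = g + 7 - 2\epsilon_2 - 3\epsilon_3 - 4\epsilon_5$.
\end{lemma}

\begin{proof}
Apply (\ref{KleinEq}) with $n = a_i(g-1)$, and note that $\sum a_i = 30$. Among the $a_i$, each nonzero residue occurs four times modulo $2$, three times modulo $3$, and twice modulo $5$. The fractional parts therefore add up to $2\epsilon_2 + 3\epsilon_3 + 4\epsilon_5$. The remaining terms add up to $9 + (g-1)$, and we subtract one for $\bC^*$.
\end{proof}

\begin{lemma}
\label{RegularLem}
For a general member of $\cH$, the bundle $P_t$ is regular for every $t \in \bP^1$.
\end{lemma}

\begin{proof}
Restrict to the open subset of $\cH$ given by Proposition \ref{VanishingProp}. The map $(P, t) \mapsto P_t$ is smooth wherever $\Gamma_t$ is trivial. By Theorem \ref{EllipticThm}(ii), those pairs with $P_t$ not regular have codimension at least two, so they do not dominate $\cH$.

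It remains to treat finitely many points $t$, with $\Gamma_t = \langle \gamma \rangle \neq 1$. The action of $\gamma$ reduces $P_t$ to the connected semisimple group $C_G(\gamma)$. By Proposition \ref{VanishingProp}, this reduction is general in its topological type. By Theorem \ref{EllipticThm}(iii), it is flat and unitary. Its two commuting holonomies lie in a maximal torus of $G$, so $\fh = H^0(\ad P_t)$ is reductive of rank eight.

By generality, the dimension of $\fh$ is constant under deformations of the reduction. Hence the cup product
$$H^1(\ad P_t)^{\gamma} \otimes \fh \to H^1(\ad P_t)$$
vanishes. By Serre duality, this says that $[\fh, \fh]^{\gamma} = 0$. An automorphism of finite order of a nonzero semisimple Lie algebra has nonzero fixed vectors. Therefore $\fh$ is abelian, and $\dim \fh = 8$.
\end{proof}

For such a bundle $P$, let $\cR^0$ and $\cR^1$ be the direct images of $\ad P$ on $\bP^1$. They are dual vector bundles of rank eight. By (\ref{Ch2Eq}), $\deg \cR^1 = 30b$.

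\begin{proposition}
\label{DominantProp}
The map $\sigma$ is dominant. At a general point, the kernel of its differential is $H^1(\cR^0)^{\Gamma}$.
\end{proposition}

\begin{proof}
The pullbacks of the $f_i$ have no common zero. Differentiating the $f_i$ under deformations of $P_t$ gives a map of vector bundles
$$\cR^1 \to \left(\bigoplus_i \cO(a_ib)\right) \Big/ \, \cO,$$
where $\cO$ is embedded by the Euler vector $(a_if_i)$. This map is generically an isomorphism by Theorem \ref{EllipticThm}(ii). Both sides have degree $30b$, so it is an isomorphism. Hence $H^0(\cR^1)^{\Gamma}$ is the tangent space of $\mathbf{P}$, regarded as an orbifold. The differential of $\sigma$ is the surjection in the Leray sequence
$$0 \to H^1(\cR^0)^{\Gamma} \to H^1(\ad P)^{\Gamma} \to H^0(\cR^1)^{\Gamma} \to 0. \qedhere$$
\end{proof}

\subsection{The Fibers}

In \cite{Donagi, FMW}, bundles with given spectral data are described by Prym varieties. We need only the following weaker statement.

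\begin{proposition}
\label{FiberProp}
A component $F$ of a general fiber of $\sigma$ satisfies $\kappa(F) \leq 0$.
\end{proposition}

\begin{proof}
Let $P \in F$ be general. Choose a nonempty $\Gamma$-invariant open set $U \subset \bP^1$ on which $\Gamma$ acts freely and over which the connected automorphism groups of the $P_t$ form a torus $\cA$, with Lie algebra $\cR^0|_U$. Let $\Sigma \to U$ be the \'etale cover of degree $240$ whose points $p$ are the coroots $\alpha_p$ of the tori $\cA_t$.

Given $p \in \Sigma$ over $t$ and a coordinate $z$ centered at $t$, we can reglue $P$ along $E \times \{t\}$ by the automorphism $\alpha_p(z)$. More generally, an effective divisor $\Delta$ on $\Sigma$ gives an $\cA$-torsor: apply the tautological coroot to $\cO(\Delta)$ and take the norm. This torsor is trivialized away from the image of $\Delta$, so we can twist $P$ by it to get a bundle $P_{\Delta}$. The construction is algebraic in $\Delta$, and it preserves the isomorphism class of every $P_t$. If $\Delta$ is pulled back from $\Sigma/\Gamma$, then $P_{\Delta}$ is equivariant.

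Take a reduced invariant divisor $\Delta_0$ that is also invariant under negation of coroots. The modifications cancel in pairs, so $P_{\Delta_0} = P$. Moving the orbit of one point $p$ of $\Delta_0$ deforms $P$ by the class in $H^1(\cR^0)^{\Gamma}$ of the sum of the translates of the principal part $\alpha_p/z$. As $p$ varies, these classes span $H^1(\cR^0)^{\Gamma}$. Indeed, an invariant section of $(\cR^0)^{\vee} \otimes K_{\bP^1}$ that pairs trivially with all of them annihilates every coroot over $U$, so it is zero.

Choose $\Delta_0$ so that its points already give a spanning set, and so that its degree on each component of $\Sigma/\Gamma$ exceeds the genus of that component. Let $X$ be the product of symmetric powers of these components that contains $\Delta_0$. By Corollary \ref{OpenCor}, $\Delta \mapsto P_{\Delta}$ defines a rational map $X \dashrightarrow \cH$. The induced map $\bP^1 \to M$ does not vary, so the image lies in $F$. By Proposition \ref{DominantProp}, the map $X \dashrightarrow F$ is dominant.

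The variety $X$ is birational to $A \times \bP^r$ for an abelian variety $A$. Pluricanonical forms on a smooth projective model of $F$ pull back injectively to holomorphic covariant tensors on $A \times \bP^r$. All such tensors come from translation invariant tensors on $A$. Two pullbacks of the same degree are proportional at a general point, so they are linearly dependent. Hence every plurigenus of $F$ is at most one.
\end{proof}

\section{Computation of the Kodaira Dimension}
\label{KodairaSect}

\begin{proof}[Proof of Thm. \ref{MainThm}]
By (\ref{EasyAdd}) and Propositions \ref{DominantProp} and \ref{FiberProp}, we have $\kappa(\cH) \leq \dim \mathbf{P}$. By Lemma \ref{DimLem}, it remains to prove the opposite inequality.

By Theorem \ref{EllipticThm}(i), $\theta_L$ is a polynomial of weighted degree $60$ in the $f_i$. Hence the sections $\theta_{t,L}$ are pulled back from $\mathbf{P}$. We claim that they span a linear system that is generically finite on $\mathbf{P}$. For $L \neq \cO_E$, the section $\theta_L$ vanishes at the class of $x \in E \otimes \Lambda$ exactly when $L^{-1}$ corresponds to $\alpha(x)$ for some root $\alpha$. These values determine $x$ up to finitely many choices. Thus, at a general point of $\mathbf{P}$, the zero set of $\theta_{t,L}$ in the variables $(t,L)$ determines the map $\bP^1 \to M$ up to finitely many choices. That map determines the point of $\mathbf{P}$, which proves the claim.

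Apply Corollary \ref{FormsCor} with $\eta$ an even power of the translation invariant volume form on $E^b$. For general $(t,L)$, we obtain a pluricanonical form $u(\theta_{t,L}^n)$ that is regular on a smooth projective model. Here $u: \cT^{60n} \to K_{\cH}^{30n}$ is an isomorphism, and the pair $(n, u)$ may depend on $(t,L)$.

The group $\cO(\cH)^*/\bC^*$ is finitely generated, so there are only countably many pairs $(n,u)$ up to scalars. One of them therefore occurs for a Zariski dense set of $(t,L)$. The corresponding sections $\theta_{t,L}$ span the whole linear system above, and the functions
$$\left(\theta_{t,L}/\theta_{t',L'}\right)^n$$
are ratios of regular pluricanonical forms. Since $\sigma$ is dominant, they generate a field of transcendence degree $\dim \mathbf{P}$. Hence $\kappa(\cH) \geq \dim \mathbf{P}$.
\end{proof}

\begin{proof}[Proof of Thm. \ref{HigherGenusThm}]
Fix $(t,L)$ with $\theta_{t,L} \neq 0$. The bundle $K_{Y^b}$ is ample, so the ratios of the symmetric sections of a suitable power generate the function field of $\Sym^b Y$. By Corollary \ref{FormsCor}, these are ratios of regular pluricanonical forms on a smooth projective model of $\cH$. Hence $\kappa(\cH) = b$.
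\end{proof}

\end{document}
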